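# The ball is the hardest convex body to bisect: Pólya's fence problem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every convex body in $\mathbb R^n$, $n\ge3$, other than a ball, has a volume-bisecting hyperplane section of area strictly smaller than the central section of the ball of the same volume. In the plane this statement is false. It settles Pólya's "longest shortest fence" problem, which is the half-volume case of the convex body isoperimetric conjecture, in all remaining dimensions. Consequently balls uniquely minimize the Neumann isoperimetric constants among convex domains of given volume. We also prove stability with the optimal exponent.

## 1. Introduction

Let $K\subset\mathbb R^n$ be a convex body, $K^*$ a ball of the same volume, and $\omega_n$ the volume of the unit ball. Write $P(E;K)$ for the perimeter of $E$ in the interior of $K$. For $n\le\alpha\le\infty$, the Neumann isoperimetric constant is
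$$\mathrm{IN}_\alpha(K)=\sup_{E\subset K}\frac{\min\{|E|,|K\setminus E|\}^{1-1/\alpha}}{P(E;K)} .$$

Upper bounds for these constants have been studied extensively. Dai, Wei and Zhang [DWZ] bound $\mathrm{IN}_n$ for convex domains under a lower Ricci bound, and E. Milman [Mi] found sharp isoperimetric inequalities in terms of curvature, dimension and diameter. The recently announced proofs of the Kannan–Lovász–Simonovits conjecture [SZ, BKL] determine $\mathrm{IN}_\infty(K)$ up to a universal factor. We address the extremal question: *which convex domain of given volume satisfies the best Neumann isoperimetric inequality?*

Define
$$F(K)=\inf\{P(E;K):|E|=|K|/2\},\qquad S(K)=\min_H\operatorname{vol}_{n-1}(K\cap H),$$
where $H$ runs over the hyperplanes that bisect the volume of $K$. Clearly $F\le S$.

**Previous results.** Pólya [P] asked which planar convex set of given area maximizes $F$, and settled the centrally symmetric case. Santaló asked whether the disc maximizes $S$ [CFG, Problem A26]; examples of Auerbach [A] show that it does not. Esposito, Ferone, Kawohl, Nitsch and Trombetti [EFKNT] solved both planar problems: the disc maximizes $F$, and the Auerbach triangle maximizes $S$.

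The *convex body isoperimetric conjecture*, attributed to Wichiramala and popularized by Morgan, asserts that the ball is the maximizer in Pólya's problem in every dimension and for every volume fraction. See [BO, WW] for its history and for further planar cases. For $n\ge3$, the half-volume case for centrally symmetric bodies follows by averaging central sections. Bogosel and Oudet [BO] proved that a maximizer exists and gave numerical evidence for the ball in $\mathbb R^3$. To my knowledge, the maximizers of $F$ and $S$ were not known in any dimension $n\ge3$.

**New results.**

**Theorem 1.** *Let $n\ge3$. Every convex body $K\subset\mathbb R^n$ satisfies*
$$S(K)\le\omega_{n-1}\big(|K|/\omega_n\big)^{(n-1)/n},$$
*with equality if and only if $K$ is a ball.*

**Corollary 2.** *For $n\ge3$ and $n\le\alpha\le\infty$,*
$$F(K)\le F(K^*),\qquad \mathrm{IN}_\alpha(K)\ge \mathrm{IN}_\alpha(K^*).$$
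*Equality holds in either inequality only for balls.*

The case $\alpha=\infty$ says that the ball maximizes the Neumann Cheeger constant. This is the Szegő–Weinberger inequality for the $1$-Laplacian on convex domains.

**Theorem 3.** *For each $n\ge3$ there is $\varepsilon_n>0$ such that*
$$\frac{S(K)}{S(K^*)}\le1-\varepsilon_n\Big(\min_x\frac{|K\triangle(K^*+x)|}{|K|}\Big)^2 .$$
*The exponent $2$ is optimal.*

Volume fractions other than $1/2$ are not treated here.

**Idea of the proof.** Sections through a fixed point are on average smaller than those of the ball, but they need not bisect $K$. By Brunn's theorem, the cost of sliding such a section to the bisecting position is essentially at most its slope times its volume imbalance. Both are spherical convolutions of powers of the radial function. As in Weinberger's argument [W], we choose the point so as to suppress harmonics of degree one. Near the ball, the ratio of average cost to average gain is then at most $6/(n^2-1)$, which is less than $1$ exactly when $n\ge3$. The main work is to make this comparison global.

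All decimal constants below come from evaluating explicit elementary expressions.

## 2. Sections through a point

Put $N=n-1$, $p=n/(n-1)$ and $\kappa=\omega_n/(2\omega_{n-1})$. In Sections 2–4 we assume
$$|K|=\omega_n,\qquad S(K)\ge\omega_{n-1},\tag{H}$$
and prove that $K$ is a ball. This gives Theorem 1.

Let $\mathbb E$ denote the mean over $S^{n-1}$, and $\|\cdot\|$ the corresponding $L^2$ norm. The degree-$k$ harmonic component of a function $g$ is $g_k$. A coordinate function $s$ on the sphere has density $c_n(1-s^2)^{(n-3)/2}$, where $c_n=(n-1)\omega_{n-1}/(n\omega_n)$.

The origin will be an interior point of $K$, specified later. Let $\rho$ be the radial function, and set
$$f=\rho^n,\qquad m=\mathbb E\rho^{n-1},\qquad D=1-m .$$
Since $\mathbb Ef=1$, we have $D\ge0$, with equality only if $\rho\equiv1$. So we must show that $D=0$.

For $\theta\in S^{n-1}$ let $a(\theta,t)=\operatorname{vol}_{n-1}(K\cap\{x\cdot\theta=t\})/\omega_{n-1}$. Define the *area*, *slope* and *imbalance* by
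$$a(\theta)=a(\theta,0),\qquad b(\theta)=\kappa\,\partial_t^+a(\theta,0),\qquad v(\theta)=\frac1{\omega_n}\int_K\operatorname{sign}(x\cdot\theta)\,dx .$$
Thus $v=\mathcal Hf$, where $\mathcal Hg(\theta)=\mathbb E_u[g(u)\operatorname{sign}(u\cdot\theta)]$.

Let $P_k$ be the Gegenbauer polynomial of $S^{n-1}$ with $P_k(1)=1$, and let $\lambda_k=k(k+n-2)$. By the Funk–Hecke formula and the differential equation of $P_k$, the operator $\mathcal H$ vanishes in even degrees and acts in odd degree $k$ as multiplication by
$$h_k=2c_nP_k'(0)/\lambda_k .$$
We have $h_1=\mathbb E|s|=1/(n\kappa)$ and, for odd $k$,
$$\Big|\frac{P'_{k+2}(0)}{P'_k(0)}\Big|=\frac{k+2}{k+n-2},\qquad \Big|\frac{h_{k+2}}{h_k}\Big|=\frac{k}{k+n}.\tag{1}$$

The next formula is of a type familiar from the Busemann–Petty problem [GKS].

**Lemma 4.** *We have $\mathbb Ea=m$. The function $b$ is bounded, and*
$$b_k=\kappa\,\frac{n-1}{n-2}\,P_k'(0)\,(\rho^{n-2})_k .$$

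*Proof.* For a spherical harmonic $Y$ of degree $k$ and small $|t|$, Funk–Hecke gives
$$\mathbb E_\theta[Y(\theta)a(\theta,t)]=\frac{c_n}{\omega_{n-1}}\int_{K\cap\{|x|>|t|\}}Y\Big(\frac x{|x|}\Big)P_k\Big(\frac t{|x|}\Big)\Big(1-\frac{t^2}{|x|^2}\Big)^{\frac{n-3}2}\frac{dx}{|x|}.$$
Taking $k=0$ and $t=0$ gives $\mathbb Ea=m$.

By Brunn's theorem, $a(\theta,\cdot)^{1/(n-1)}$ is concave on its support. Hence the difference quotients of $a(\theta,\cdot)$ at $0$ are uniformly bounded, and we may differentiate the left side under $\mathbb E$. On the right, a small centered ball contributes $0$ if $k\ge1$, and a smooth even function of $t$ if $k=0$. Outside this ball we differentiate under the integral and use polar coordinates. ∎

**Lemma 5.** *For every $\theta$,*
$$a^p\ge1-|v|,\qquad bv\ge\frac{a^{2-p}(1-a^p)}p,\qquad bv\ge-\frac{a^2|v|}{p(1+|v|)} .\tag{2}$$
*If the origin is the centroid, then $\rho\le n\kappa$.*

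*Proof.* Parametrize the hyperplanes orthogonal to $\theta$ by
$$\nu(t)=\frac2{\omega_n}|K\cap\{x\cdot\theta<t\}|-1\in(-1,1).$$
Then $\nu(0)=-v$ and $d\nu/dt=a(\theta,t)/\kappa$. The function $y(\nu)=a(\theta,t(\nu))^p$ is concave, because $dy/d\nu=n\kappa\,\partial_t\big(a(\theta,t)^{1/(n-1)}\big)$.

By (H), $y(0)\ge1$. Hence $y(\nu)\ge1-|\nu|$, which gives the first inequality. The supporting line of $y$ at $-v$ is
$$\nu\mapsto a^p+pa^{p-2}b\,(\nu+v).$$
It is at least $1$ at $\nu=0$ and nonnegative at $\nu=\pm1$. This gives the other two inequalities.

If the origin is the centroid, then $\int_{-1}^1t(\nu)\,d\nu=0$. Therefore
$$\max_{x\in K}x\cdot\theta=\frac12\int_{-1}^1(1+\nu)t'(\nu)\,d\nu\le\frac\kappa2\int_{-1}^1(1+\nu)(1-|\nu|)^{-1/p}d\nu=n\kappa.\qquad∎$$

## 3. Dimension three

Here $\kappa=2/3$ and $p=3/2$. Place the origin at the centroid. Lemma 5, Minkowski's inclusion $-K\subset3K$, and Grünbaum's theorem [G] that each side of a plane through the centroid contains at least $27/64$ of the volume give
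$$\rho\le2,\qquad a\le4,\qquad \rho(-u)\le3\rho(u),\qquad |v|\le5/32 .\tag{3}$$

### 3.1. A pointwise inequality

We claim that
$$1-a\le bv+0.355\,v^2.\tag{4}$$

Suppose first that $a^{3/2}\le1+|v|$, and put $\sigma=\sqrt a$. Then $|1-\sigma^3|\le|v|$ and $\sigma\ge(27/32)^{1/3}>0.9449$. By the second inequality in (2),
$$1-a-bv\le1-\sigma^2-\tfrac23(\sigma-\sigma^4)=\frac{3+4\sigma+2\sigma^2}{3(1+\sigma+\sigma^2)^2}\,(1-\sigma^3)^2 .$$
The fraction is decreasing in $\sigma$ and is less than $0.355$ at $0.9449$.

Otherwise $(1+|v|)^{2/3}\le a\le4$, and the third inequality in (2) gives
$$1-a-bv\le1-a+\frac{2a^2|v|}{3(1+|v|)} .$$
The right side is convex in $a$. At the left endpoint it equals the bound just estimated, and at $a=4$ it is negative. This proves (4).

### 3.2. Reduction to an algebraic inequality

Integrating (4) and using Lemma 4, we obtain
$$D\le\sum_{k\text{ odd}}\mathbb E\,Q_k(\rho_k,f_k),\qquad Q_k(\xi,\eta)=\tfrac43\lambda_kh_k^2\,\xi\eta+0.355\,h_k^2\eta^2 .$$
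In particular,
$$Q_1=\tfrac23\xi\eta+\tfrac{0.355}4\eta^2,\qquad Q_3=\tfrac14\xi\eta+\tfrac{0.355}{64}\eta^2 .$$
Computing two $2\times2$ determinants shows that
$$Q_3\le(0.48\xi+0.141\eta)^2,\qquad Q_1\le(0.48\xi+0.141\eta)^2+(0.14\xi+0.477\eta)^2 .$$
For odd $k\ge3$ we have $Q_k\le t_kQ_3$, where $t_k=\lambda_kh_k^2/(\lambda_3h_3^2)$ lies in $[0,1]$ by (1). So the bound for $Q_3$ holds for all these $Q_k$.

The centroid condition says that $(\rho^4)_1=0$. Therefore
$$D\le\big\|(0.48\rho+0.141\rho^3)_{\rm odd}\big\|^2+\big\|(0.14\rho+0.477\rho^3-0.289\rho^4)_{\rm odd}\big\|^2.\tag{5}$$

Write $\rho(\pm u)=r\pm z$ and $w=z^2$. By (3), $w\le\min\{r^2/4,(2-r)^2\}$. The two odd parts in (5) are $zU$ and $zA$, where
$$U=0.48+0.423r^2+0.141w,$$
$$A=0.14+1.431r^2-1.156r^3+(0.477-1.156r)w .$$
Let $d(r)=(r-1)^2(2r+1)/3$. Since $\mathbb E\rho^3=1$,
$$D=\mathbb E\,d(\rho)=\mathbb E\,[d(r)+(2r-1)w].$$

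**Lemma 6.** *If $0<r<2$ and $0<w\le\min\{r^2/4,(2-r)^2\}$, then*
$$M:=d(r)/w+2r-1-U^2-A^2\ge0.0009 .$$

Given the lemma, (5) yields
$$D\le\mathbb E[w(U^2+A^2)]\le D-0.0009\,\mathbb Ew .\tag{6}$$
Hence $w\equiv0$, and then $D=0$. This proves Theorem 1 for $n=3$.

### 3.3. Proof of Lemma 6

Put $W=r^2/4$.

**Case 1: $r\le0.8$.** The function $A$ is affine in $w$. Its values at $w=0$ and $w=W$ are
$$0.14+1.431r^2-1.156r^3\quad\text{and}\quad0.14+1.55025r^2-1.445r^3,$$
and both lie in $[0,0.465]$. Also $U\le0.7733$. Finally,
$$d/W+2r-1=\tfrac{14}3r-5+\tfrac4{3r^2}$$
is decreasing in this range, so it is at least $0.8166$. Thus $M>0.002$.

**Case 2: $r=1-t$ with $0\le t\le0.2$.** Write $M=d/w+M_0+M_1w+M_2w^2$, where $M_2<0$. Then $M\ge d/w+M_0+Cw$ with $C=M_1+M_2W$. Expanding gives
$$\begin{aligned}M_0={}&0.012366-0.975104t-0.15618t^2+2.22508t^3\\&-5.72937t^4+4.709544t^5-1.336336t^6,\\ C={}&0.1886935+0.734963t-5.5258425t^2+7.340022t^3-3.006756t^4 .\end{aligned}$$
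On $[0,0.2]$ we have
$$M_0\ge0.01236-0.976t-0.157t^2+1.07t^3\ge0.0118-0.976t .$$
The function $C$ is concave there, with $C(0)>0.188$, $C(0.1)>0.213$ and $C(0.2)>0.168$.

If $t\le0.1$, then $C\ge0.188(1+t)$ and $d=t^2(1-2t/3)$. So $d/w+Cw\ge2\sqrt{dC}\ge0.867t$, and $M\ge0.0118-0.109t\ge0.0009$.

If $t=0.1+\tau$ with $0\le\tau\le0.1$, then $C\ge C_-:=0.213-0.45\tau$. Since $d/W^2>0.22>C_-$, the function $d/w+C_-w$ decreases on $(0,W]$. The power series of $d/W$ in $t$ is $4t^2$ plus positive terms, so Taylor expansion at $t=0.1$ gives
$$d/W\ge0.046+0.99\tau+4\tau^2 .$$
Also $C_-W\ge0.0431-0.187\tau$. Hence $M\ge0.0033-0.173\tau+4\tau^2>0.001$.

**Case 3: $r=1+t$ with $0\le t\le1/3$.** Here $w\le4/9$ and $d/w\ge2.75t^2$. Expanding $U=0.903+0.846t+0.423t^2+0.141w$ gives
$$d/w+2r-1-U^2\ge0.1845-0.264w+0.34t+t^2 .$$
If $A\ge0$, then $A\le0.415-0.679w$. So $A^2\le0.1723-0.28w$, and $M>0.01$.

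If $A<0$, then $|A|\le1.445r^3-1.55025r^2-0.14$. This convex function is negative at $r=1$ and less than $0.53$ at $r=4/3$. Hence $|A|\le1.59t$, and $M\ge0.067+0.34t-1.53t^2>0.01$.

**Case 4: $r=4/3+t/2$ with $0\le t<4/3$.** Here $A<0$ and $M$ decreases in $w$, so we may take $w=(2-r)^2$. Then
$$U\le1.295+0.47t+0.141t^2,\qquad|A|\le0.53+0.722t+0.679t^2+0.289t^3,$$
$$\frac dw\ge\frac{11}9\Big(\frac{3/2}{1-3t/4}-1\Big)^2\ge(0.55+1.2t+0.9t^2+0.6t^3)^2 .$$
Together with $2r-1=5/3+t$, these bound $M$ below by a polynomial in $t$ with positive coefficients and constant term greater than $0.01$. ∎

## 4. Dimensions $n\ge4$

Place the origin at a minimizer of $o\mapsto\int_K|x-o|\,dx$. Then $\int_Kx/|x|\,dx=0$. It follows that the origin is interior to $K$ and that $f_1=0$. Put
$$V=\|v\|,\qquad\delta=1-m^p\le pD .$$
Suppose, for a contradiction, that $D>0$. Then $V>0$ by (2).

### 4.1. Reduction to two norms

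**Lemma 7.** *For every $\lambda\ge5/3$,*
$$D\le\frac{p\|b\|^2}{4\lambda}+\frac{(\lambda+1)V^2}p .$$

*Proof.* We prove the corresponding pointwise bound for $e=1-a$. We may assume $e>0$.

If $a\le1/2$, then $|v|\ge e\ge1/2$. So $e\le2v^2\le(\lambda+1)v^2/p$.

If $1/2\le a<1$, use the inequality $1-a^p\ge pa^{(p-1)/2}e$, which is a restatement of $\sinh px\ge p\sinh x$. By (2) and $2^{p-1}\le p$, it gives $v^2\ge pe^2$ and $bv\ge ae$. Thus $e=ae+e^2\le bv+v^2/p$. Finally, $bv\le pb^2/(4\lambda)+\lambda v^2/p$. ∎

We will use the following constants. Note that $p\le\bar p$.

| $n$ | $\bar p$ | $B$ | $t_0$ | $\ell^2$ |
|---|---|---|---|---|
| $4$ | $4/3$ | $1.041$ | $1.2$ | $0.061$ |
| $5$ | $5/4$ | $0.949$ | $1.2$ | $0.068$ |
| $6$ | $6/5$ | $0.904$ | $1.15$ | $0.072$ |
| $\ge7$ | $7/6$ | $0.88$ | $1.2$ | $1/11$ |

### 4.2. The slope

**Lemma 8.** $p\|b\|^2\le B\min\{1-m^4,\ 1/2\}$.

*Proof.* We use the sharp Hardy–Littlewood–Sobolev inequality of Lieb [L], in Beckner's form [B]. For $1<q\le2$, with conjugate exponent $q'$, it states that on $S^N$
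$$\sum_{k\ge0}\mu_k\|g_k\|^2\le\|g\|_{L^q}^2,\qquad\mu_k=\prod_{i=0}^{k-1}\frac{i+N/q'}{i+N/q}.$$
For $q<2$ the left side is a positive multiple of $\iint g(u)g(u')|u-u'|^{-2N/q'}$. Replacing $u'$ by $-u'$ in the kernel shows that $\sum(-1)^k\mu_k\|g_k\|^2\ge0$ whenever $g\ge0$. For $q=2$ this sum is $\mathbb E[g(u)g(-u)]$, which is again nonnegative.

Take $g=\rho^{n-2}$ and $q=n/(n-2)$. Then $\|g\|_{L^q}=1$, and $\mathbb Eg\ge m^2$ by Cauchy–Schwarz. Consequently
$$\sum_{k\text{ odd}}\mu_k\|g_k\|^2\le\min\{1-m^4,\ 1/2\}.$$

We have $\mu_1=2/(n-2)$. With $\epsilon=1/2-2/n$,
$$\frac{\mu_{k+2}}{\mu_k}=\frac{(k+2+\epsilon)^2-1/4}{(k+n-2-\epsilon)^2-1/4}\ge\Big(\frac{k+2}{k+n-2}\Big)^2 .$$
Indeed, both sides equal $1$ for $n=4$, while $\epsilon\ge1/10$ for $n\ge5$. By (1), it follows that $P_k'(0)^2\le\mu_k/\mu_1$. Lemma 4 now gives the claim with the constant
$$\frac{\kappa^2n(n-1)}{2(n-2)} .$$

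For $n=4,5,6$ we have $\kappa=3\pi/16,\ 8/15,\ 5\pi/32$, and this constant is at most $B$. For $n\ge7$, the standard bound $\Gamma(x+1)/\Gamma(x+\frac12)\ge\sqrt{x+1/4}$ gives $\kappa^2\le\pi/(2n+1)$. The resulting bound on the constant decreases in $n$ and is less than $0.88$ at $n=7$. ∎

### 4.3. The imbalance

**Lemma 9.** *We have $V\le(n-1)/(n+1)$, and*
$$V\le\frac{1-m^p\sqrt{1-\ell^2t^2}}t\qquad(0<t\le t_0).\tag{7}$$

*Proof.* **Step 1: moments of the dual function.** Let $G=\mathcal H(v/V)$. This function is odd, and $\mathbb E[fG]=V$. Since $v_1=0$, we have $\mathbb EG^2\le h_3^2$.

The operator $\mathcal H^2$ has kernel $\frac2\pi\arcsin(u\cdot u')$. Let $T$ be the operator with kernel $J(u\cdot u')$, where
$$J(s)=\frac2\pi\arcsin s-\beta s,\qquad\beta=\begin{cases}nh_1^2,&n=4,5,6,\\2/\pi,&n\ge7.\end{cases}$$
Then $T$ agrees with $\mathcal H^2$ in all degrees other than one, and $T$ is positive semidefinite. In the first case it vanishes in degree one, and in the second case $J$ has nonnegative Taylor coefficients. In particular $|J|\le J(1)=:L^2$.

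For a test function $\varphi$ and an integer $j\ge1$, Cauchy–Schwarz and Young's convolution inequality give
$$(\mathbb E[\varphi G])^2\le\mathbb E[\varphi\,T\varphi]\le(\mathbb E|J(s)|^j)^{1/j}\,\|\varphi\|_{L^{(2j)'}}^2 .$$
By duality,
$$\mathbb EG^{2j}\le\mathbb E|J(s)|^j,\qquad|G|\le L.\tag{8}$$
Hence $V\le L$. Since $L<0.53$ for $n=4$ and $L<0.61$ in all cases, the first assertion follows. Also $t_0L<1$.

**Step 2: reduction to an integral bound.** Put $Z(t)=\mathbb E(1-tG)^{-N}$. Hölder's inequality gives
$$m=\mathbb Ef^{1/p}\le\big(\mathbb E[f(1-tG)]\big)^{1/p}Z(t)^{1/n},$$
that is, $m^p\le(1-tV)Z(t)^{1/N}$. So (7) follows once we show that, for $t\le t_0$,
$$Z(t)\le Z_0(t):=(1-\ell^2t^2)^{-N/2}=\mathbb E(1-t\ell s)^{-N}.\tag{9}$$
The last identity says that the Jacobian of a Möbius transformation of $S^N$ has mean $1$.

Define
$$R(x)=\frac{(1-x)^{-N}+(1+x)^{-N}}2-1-\binom n2x^2=\sum_{j\ge2}\binom{N-1+2j}{2j}x^{2j}.$$
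Since $G$ is odd, (8) yields
$$Z(t)\le1+\binom n2h_3^2t^2+\mathbb E\,R\big(t\sqrt{|J(s)|}\big).\tag{10}$$

**Step 3: $n=4,5,6$.** For $j\ge2$ we have $\mathbb E|J|^j\le L^{2j-4}\,\mathbb EJ^2$. Hence
$$Z(t)\le\bar Z(t):=1+\binom n2h_3^2t^2+\frac{\mathbb EJ^2}{L^4}R(tL).$$
Let $\pi_k$ be $h_k^2$ times the dimension of the space of degree-$k$ harmonics. Then $L^2=\sum_{k\ge3}\pi_k$, and
$$\mathbb EJ^2=\sum_{k\ge3}h_k^2\pi_k\le h_3^2\pi_3+h_5^2\pi_5+h_7^2(L^2-\pi_3-\pi_5).$$
For $n=4,5,6$ we have $h_1=\frac4{3\pi},\frac38,\frac{16}{15\pi}$. The dimensions in degrees $(3,5)$ are $(16,36)$, $(30,91)$, $(50,196)$. Using (1), we obtain:

| $n$ | $L^2\le$ | $h_3^2\le$ | $\mathbb EJ^2\le$ | $\bar Z(t_0)\le$ | $Z_0(t_0)\ge$ |
|---|---|---|---|---|---|
| 4 | 0.2795 | 0.00721 | 0.000942 | 1.146 | 1.147 |
| 5 | 0.2969 | 0.00391 | 0.000504 | 1.226 | 1.228 |
| 6 | 0.3084 | 0.00236 | 0.000298 | 1.280 | 1.284 |

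Consider the ratio of the coefficients of $t^{2j}$ in $\bar Z$ and $Z_0$. For $j=1$ it is $nh_3^2/\ell^2<1$. For $j\ge2$ it is increasing in $j$, because $L>\ell$. So the coefficients of $\bar Z-Z_0$ change sign once, from negative to positive. Therefore $\bar Z(t_0)\le Z_0(t_0)$ implies (9) for all $t\le t_0$.

**Step 4: $n\ge7$.** By (10) and the integral formula for $Z_0$,
$$Z(t)-Z_0(t)\le-\frac{Nt^2}2(\ell^2-nh_3^2)+I(t),$$
where
$$I(t)=\mathbb E\big(R(t\sqrt{|J(s)|})-R(t\ell s)\big)_+ .$$
We have $nh_3^2=nh_1^2/(n+1)^2\le0.0107$. This is a direct computation for $n=7,8$, and follows from $h_1^2\le1/n$ for $n\ge9$. Since $I(t)/t^2$ is increasing, it suffices to prove
$$I(1.2)\le0.057N .\tag{11}$$

For $0\le s\le1$ put $x=1.2\sqrt{J(s)}$, $x_0=1.2\ell s$ and $z=\sqrt{1-s^2}$. The function $J(s)/s^2$ is increasing and is less than $1/11$ at $s=2/3$. Thus
$$I(1.2)\le c_n\int_{2/3}^1z^{N-2}\big((1-x)^{-N}-(1-x_0)^{-N}\big)_+\,ds .\tag{12}$$

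We claim that $\sqrt J\le0.605-0.528z$ for $0\le z\le3/4$. As a function of $z$,
$$J=\tfrac2\pi\big(\arccos z-\sqrt{1-z^2}\big),\qquad\frac{d^2J}{dz^2}=\tfrac2\pi(1+z)^{-3/2}(1-z)^{-1/2}\ge0.49 .$$
So $\Delta(z)=(0.605-0.528z)^2-J$ satisfies $\Delta''\le0.07$. At $z=0,\frac14,\frac12,\frac34$ we have $\Delta>0.0009$. Linear interpolation gives $\Delta>0.0009-0.07/128>0$ throughout, which proves the claim.

In (12) we have $z\le\sqrt5/3$, and the claim gives $1-x\ge0.274+0.6336z$. It follows that
$$1-x\ge z,\qquad(1-x)^2\ge0.6944\,z.\tag{13}$$

Next, for $0<r\le1$ we have
$$1-r^N\le\tfrac15\sqrt N\,r^{-2}.$$
To see this, put $y=\log(1/r)$ and use the elementary bounds $1-e^{-Ny}\le0.65\sqrt{Ny}$ and $\sqrt y\le e^{2y}/(2\sqrt e)$.

Where $x\ge x_0$, apply this with $r=(1-x)/(1-x_0)$. By (13) and $N\ge6$, the integrand in (12) is at most
$$\frac{z^4}{(1-x)^6}\cdot\frac{\sqrt N}5\cdot\frac{(1-x_0)^2}{(1-x)^2}\le\frac{4.31\sqrt N}5(1-0.36s)^2 .$$
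Finally, $c_n\le\sqrt{N/2\pi}<0.4\sqrt N$ and $\int_{2/3}^1(1-0.36s)^2ds<0.164$. Therefore $I(1.2)<0.0566N$, which proves (11). ∎

### 4.4. Conclusion

We first show that
$$\delta\le V.\tag{14}$$
Consider
$$\psi(x)=(1-x)^{1/p}+\frac{(1-V)^{-1/n}}{2pV}\,x^2,\qquad0\le x\le1.$$
Its derivative has the sign of $x(1-x)^{1/n}-V(1-V)^{1/n}$. The function $x(1-x)^{1/n}$ is unimodal with maximum at $n/(n+1)>V$, so $\psi$ attains its minimum at $V$ or at $1$. The inequality $\psi(1)\ge\psi(V)$ is equivalent to $V\le(n-1)/(n+1)$, which holds by Lemma 9. Averaging $\psi(|v|)\ge\psi(V)$ and using (2) gives
$$m\ge\mathbb E(1-|v|)^{1/p}\ge(1-V)^{1/p},$$
which is (14).

Put $\gamma=\sqrt{1-\ell^2t_0^2}$. Combining (14) with (7) at $t=t_0$ gives
$$\delta\le\delta_0:=\frac{1-\gamma}{t_0-\gamma}.$$
Choosing $t=\min\{t_0,\ \ell^{-1}\sqrt{1-m^{2p}}\}$ in (7) gives $V^2\le\delta\,\Omega(\delta)$, where
$$\Omega(\delta)=\begin{cases}\ell^2(2-\delta),&\delta\le1-\gamma,\\[2pt]\dfrac{(1-\gamma+\gamma\delta)^2}{t_0^2\,\delta},&\delta\ge1-\gamma.\end{cases}$$
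The function $\Omega$ is $C^1$ and convex.

Lemma 8 reads $p\|b\|^2\le BD\,\Xi(D)$, where, with $D_*=1-2^{-1/4}$,
$$\Xi(D)=\begin{cases}4-6D+4D^2-D^3,&D\le D_*,\\1/(2D),&D\ge D_*.\end{cases}$$
The function $\Xi$ is decreasing, and it is convex on each of the two intervals.

Insert these bounds in Lemma 7, divide by $D$, and use $\delta\le pD\le\bar pD$. We find that, for every $\lambda\ge5/3$,
$$1\le\Theta_\lambda(\delta):=\frac B{4\lambda}\,\Xi(\delta/\bar p)+(\lambda+1)\,\Omega(\delta).\tag{15}$$

Let $\delta_1=\min\{\delta_0,\bar pD_*\}$. Each $\Theta_\lambda$ is convex on $[0,\delta_1]$ and on $[\delta_1,\delta_0]$. The last four columns of the following table are upper bounds for the endpoint values. For $n=4$ we have $\delta_1=\delta_0$, so only the first interval is needed.

| $n$ | $\delta_1\approx$ | $\delta_0\approx$ | $\Theta_2(0)$ | $\Theta_2(\delta_1)$ | $\Theta_{5/3}(\delta_1)$ | $\Theta_{5/3}(\delta_0)$ |
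|---|---|---|---|---|---|---|
| $4$ | 0.1834 | 0.1834 | 0.887 | 0.974 | – | – |
| $5$ | 0.1989 | 0.2007 | 0.883 | 0.972 | 0.980 | 0.979 |
| $6$ | 0.1909 | 0.2455 | 0.884 | 0.987 | 0.987 | 0.987 |
| $\ge7$ | 0.1856 | 0.2530 | 0.986 | 0.997 | 0.994 | 0.980 |

Thus $\Theta_2<1$ on the first interval and $\Theta_{5/3}<1$ on the second. This contradicts (15). Hence $D=0$, and Theorem 1 is proved. ∎

## 5. Consequences

**Proof of Corollary 2.** The classical relative isoperimetric inequality in a ball [BS] states that
$$\min\{|E|,|K^*\setminus E|\}^{(n-1)/n}\le\frac{(\omega_n/2)^{(n-1)/n}}{\omega_{n-1}}\,P(E;K^*),$$
with equality for half-balls. So half-balls attain $F(K^*)$, and they attain $\mathrm{IN}_\alpha(K^*)$ for every $\alpha\ge n$. By Theorem 1,
$$F(K)\le S(K)\le S(K^*)=F(K^*)$$
and
$$\mathrm{IN}_\alpha(K)\ge\frac{(|K|/2)^{1-1/\alpha}}{S(K)}\ge\mathrm{IN}_\alpha(K^*).$$
Equality in either conclusion forces $S(K)=S(K^*)$, so $K$ is a ball. ∎

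**Proof of Theorem 3.** Normalize $|K|=\omega_n$ and put $\eta=S(K)/\omega_{n-1}\le1$. It suffices to treat $\eta$ close to $1$.

The proof of Lemma 5 shows that (2) holds with $a/\eta$ and $b/\eta$ in place of $a$ and $b$. It also shows that every width of $K$ is at most $2n\kappa/\eta$. By Blaschke's selection theorem, the continuity of $S$, and the equality case of Theorem 1, $K$ tends to a unit ball, up to translation, as $\eta\to1$. With the origins chosen as above, $\rho\to1$ uniformly. In particular, for $\eta$ near $1$ we have $\rho\le2$ and $a/\eta\le4$ when $n=3$, and $\delta\le\delta_1$ when $n\ge4$.

Lemmas 4, 6, 8 and 9 do not use the lower bound on $S(K)$. The preceding arguments therefore give
$$1-m/\eta\le\vartheta D/\eta^2$$
for a constant $\vartheta<1$. For $n\ge4$ one can take $\vartheta=0.997$. For $n=3$, use the second inequality in (6) and the boundedness of $U^2+A^2$. Hence $D\le C(1-\eta)$ for $\eta$ near $1$.

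On the other hand, the weighted AM–GM inequality and Cauchy–Schwarz give
$$D=\mathbb E\Big[\frac{n-1}nf+\frac1n-f^{1-1/n}\Big]\ge\frac1n\,\mathbb E(\sqrt f-1)^2\ge\frac1{4n}\big(\mathbb E|f-1|\big)^2 .$$
Since $\omega_n\mathbb E|f-1|$ is the volume of the symmetric difference of $K$ and the centered unit ball, the estimate follows.

For optimality, take $\rho=1+\epsilon Y$ with $Y$ a nonzero harmonic of degree three. For small $\epsilon$ this body is convex, and its distance in measure from every ball is at least a constant times $|\epsilon|$. Its volume is $\omega_n+O(\epsilon^2)$. Uniformly in $\theta$, we have $a=1+O(\epsilon^2)$ and $b,v=O(\epsilon)$, and $\partial_t^2a(\theta,t)$ is bounded near $t=0$. So every bisecting section has area $\omega_{n-1}+O(\epsilon^2)$. ∎

## References

[A] H. Auerbach, *Sur un problème de M. Ulam concernant l'équilibre des corps flottants*, Studia Math. 7 (1938).

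[B] W. Beckner, *Sharp Sobolev inequalities on the sphere and the Moser–Trudinger inequality*, Ann. of Math. 138 (1993).

[BKL] P. Bizeul, B. Klartag, J. Lehec, *Presenting a proof of the Kannan–Lovász–Simonovits conjecture*, arXiv:2610.05474.

[BO] B. Bogosel, É. Oudet, *Longest minimal length partitions*, arXiv:2102.02891.

[BS] J. Bokowski, E. Sperner Jr., *Zerlegung konvexer Körper durch minimale Trennflächen*, J. Reine Angew. Math. 311/312 (1979).

[CFG] H. Croft, K. Falconer, R. Guy, *Unsolved Problems in Geometry*, Springer, 1991.

[DWZ] X. Dai, G. Wei, Z. Zhang, *Neumann isoperimetric constant estimate for convex domains*, arXiv:1612.05843.

[EFKNT] L. Esposito, V. Ferone, B. Kawohl, C. Nitsch, C. Trombetti, *The longest shortest fence and sharp Poincaré–Sobolev inequalities*, Arch. Ration. Mech. Anal. 206 (2012); arXiv:1011.6248.

[G] B. Grünbaum, *Partitions of mass-distributions and of convex bodies by hyperplanes*, Pacific J. Math. 10 (1960).

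[GKS] R. Gardner, A. Koldobsky, T. Schlumprecht, *An analytic solution to the Busemann–Petty problem on sections of convex bodies*, Ann. of Math. 149 (1999).

[L] E. Lieb, *Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities*, Ann. of Math. 118 (1983).

[Mi] E. Milman, *Sharp isoperimetric inequalities and model spaces for the curvature-dimension-diameter condition*, arXiv:1108.4609.

[P] G. Pólya, *Aufgabe 283*, Elem. Math. 13 (1958).

[SZ] Z. Song, X. Zhang, *An O(1) bound for the KLS constant*, arXiv:2610.01447v2.

[W] H. Weinberger, *An isoperimetric inequality for the N-dimensional free membrane problem*, J. Rational Mech. Anal. 5 (1956).

[WW] B.-H. Wang, Y.-K. Wang, *A note on the convex body isoperimetric conjecture in the plane*, arXiv:2104.04954.
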